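\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\sB}{\mathsf B}
\newcommand{\sF}{\mathsf F}
\newcommand{\La}{\Lambda}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\iip}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\ket}[1]{\lvert #1\rangle}
\newcommand{\bra}[1]{\langle #1\rvert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
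\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\begin{document}

\title[Diffusion in an isolated Heisenberg model]{Diffusive regime for the
Hamiltonian dynamics of a quantum Heisenberg model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the isolated spin-$1/2$ Heisenberg model on the product of $\Z^d$ with
a regular tree of large but fixed degree, and on the Bethe lattice. At high
temperature, we prove that energy and spin are the only conserved densities and
that both diffuse: their correlation functions approach a heat kernel, and the
Green--Kubo integrals converge exponentially fast to strictly positive values.
There is no noise, disorder, reservoir or weak coupling limit, and the result is
stable under small perturbations that respect the symmetries. The lattice $\Z^d$
itself is not covered.
\end{abstract}

\maketitle

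\section{Introduction}

An isolated, non-integrable spin system is expected to transport its conserved
quantities diffusively. For equilibrium correlations this is a threefold claim.
The energy and the charges of continuous symmetries are the only conserved
densities. Their correlation functions spread like a heat kernel. The diffusion
constants, given by Green--Kubo integrals, are neither zero nor infinite. To
derive such behaviour from a Hamiltonian is an old open problem, see
\cite{BLR,Sp}.

Diffusion has been derived when some outside agent supplies the damping. This
may be a thermal field acting on a single particle \cite{DF,DK}, a weak random
potential in a scaling limit \cite{ESY}, or an auxiliary chaotic dynamics
\cite{BK,CLO}. It also occurs in certain solvable models, next to infinitely
many conservation laws and ballistic modes \cite{MKP}. For non-integrable spin
Hamiltonians, the known results are partial. There are lower bounds on diffusion
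constants \cite{Pr1}, and a projection theorem on the Euler scale in which the
conserved quantities are left unidentified \cite{Do}. Strictly local conserved
quantities can be classified \cite{Sh}. The recent structural theory of
\cite{JPS} also has to leave the large-time analysis of interacting models as an
input. We know of no translation invariant, isolated spin Hamiltonian, on any
infinite lattice, for which the Green--Kubo integral of the energy has been
shown to converge to a positive number.

Here we prove all three claims for the nearest neighbour Heisenberg model at
high temperature, on a lattice whose cross section is a regular tree of large
degree. Theorem \ref{thm} identifies the conserved densities and gives the heat
kernel asymptotics. Corollary \ref{cor} is the Green--Kubo formula.

Our starting point is an idea of Crawford, De Roeck and Sch\"utz \cite{CDS},
who used it for weakly coupled Markov dynamics. Sort observables by the set $E$
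of sites where they differ from the identity. A local generator that annihilates
the identity acts only if it meets $E$. A sum of such generators therefore has
strength $O(|E|)$, and a damping of rate proportional to $|E|$ controls it
uniformly in the volume, without any use of self-adjointness or positivity. An
isolated system has no such damping. We show that a non-unitary change of
variables creates it, on all translation invariant modes except four. These four
are the energy and the components of the spin. The estimate of \cite{CDS} then
controls the errors of the transformation, the temperature and the wave vector.

\section{Definition of the Dynamics}

\subsubsection*{The Lattice}
Fix $d\geq1$ and an even integer $z$, and let $F$ be the free group on $z/2$
generators. The sites are the elements of a group $\Gamma$ generated by $F$ and
$d$ further elements $s_1,\dots,s_d$. We allow two choices: either
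$\Gamma=\Z^d\times F$ with the $s_i$ the standard basis of $\Z^d$, or $\Gamma$
is free on all $z/2+d$ generators. We write $x\sim y$ if $x^{-1}y$ is a
generator or its inverse. The resulting graph is the product of $\Z^d$ with the
$z$-regular tree in the first case, and the Bethe lattice of degree $z+2d$ in
the second. Edges that come from $F$ are called \emph{transversal}; they form
disjoint $z$-regular trees. The others are \emph{longitudinal}.

The unit element is $o$, and $|x|$ is the graph distance from $x$ to $o$.
Transport is measured in the coordinate $u:\Gamma\to\Z^d$, the homomorphism that
sends $s_i$ to the $i$-th basis vector and $F$ to $0$. Translations act by left
multiplication. By \emph{point symmetries} we mean the automorphisms that
permute and invert the $s_i$ and fix the generators of $F$. In both cases there
are no triangles, two sites have at most two common neighbours, and no
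non-trivial translation preserves a finite non-empty set.

\subsubsection*{The Hamiltonian}
Each site carries a spin $1/2$ with Pauli matrices $\sigma_x^a$, $a=1,2,3$. We
consider
\begin{equation}
 H=\sum_X H(X)=\frac12\sum_{\{x,y\}:\,x\sim y}\sigma_x\cdot\sigma_y
 +\lambda\sum_X V(X).
\end{equation}
Here $V(X)$ is self-adjoint and supported in $X$, and it vanishes unless $X$ is
connected and of size at most some fixed number. We assume that $V$ is covariant
under translations and point symmetries, and that each $V(X)$ is invariant under
simultaneous rotations of all spins. The case $V=0$ is the one of main interest.

For finite $\La$ put $H_\La=\sum_{X\subset\La}H(X)$. The dynamics
$\tau_t(A)=\lim_\La\e^{\ii tH_\La}A\e^{-\ii tH_\La}$ exists in norm for local
$A$ \cite[Theorem 6.2.4]{BR}. The equilibrium state $\omega$ is the limit of the
Gibbs states $\omega_\La$ with density proportional to $\e^{-\beta H_\La}$. Its
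existence for small $|\beta|$ is standard and is recovered below. Negative
$\beta$ accounts for the ferromagnet. We write $A_x$ for the translate of $A$ by
$x$, and
\begin{equation}
 \omega(B;A):=\omega(BA)-\omega(B)\omega(A),\qquad
 \iip{B,A}_t:=\sum_{x\in\Gamma}\omega\bigl(B_x^*;\tau_t(A)\bigr).
\end{equation}

\subsubsection*{Densities and Currents}
The four obvious conserved densities are $q^0=h:=\sum_{X\ni o}H(X)/|X|$ and
$q^a=\sigma_o^a$. Their susceptibilities and spatial profiles are
\begin{equation}
 \chi_\alpha:=\iip{q^\alpha,q^\alpha}_0,\qquad
 C_\alpha(v,t):=\sum_{x:\,u(x)=v}\re\,
 \omega\bigl(q^\alpha_x;\tau_t(q^\alpha)\bigr),\qquad v\in\Z^d.
\end{equation}
Put $j^0_{xy}=\ii[h_x,h_y]$ and
$j^a_{xy}=\ii[h_x,\sigma^a_y]-\ii[h_y,\sigma^a_x]$. Then
\begin{equation}\label{eq:cont}
 \ii[H,q^\alpha_y]=\sum_x j^\alpha_{xy},\qquad j^\alpha_{xy}=-j^\alpha_{yx}.
\end{equation}
The current density in the first direction is the local observable
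$j^\alpha:=\frac12\sum_y u_1(y)j^\alpha_{oy}$.

\section{Results}

\subsection{Conservation Laws and Diffusion}

\begin{theorem}\label{thm}
For every $d\geq1$ there is $z_0$ with the following property. For every even
$z\geq z_0$ and every $V$ as above there are $\epsilon,\gamma,C>0$ such that, if
$|\beta|+|\lambda|\leq\epsilon$, the sums defining $\iip{B,A}_t$ converge
absolutely, $\chi_\alpha>0$, and there are constants $0<D_\alpha<\infty$ for
which the following holds for all $t\geq1$ and $\alpha=0,\dots,3$.
\begin{enumerate}
\item Extensive observables relax exponentially to their projection on energy
and spin: for all local $A,B$,
\begin{equation}\label{eq:proj}
 \Bigl|\iip{B,A}_t-\sum_{\alpha=0}^3
 \frac{\iip{B,q^\alpha}_0\iip{q^\alpha,A}_0}{\chi_\alpha}\Bigr|
 \leq C_{A,B}\,\e^{-\gamma t}.
\end{equation}
\item Energy and spin spread according to the heat equation:
\begin{equation}\label{eq:llt}
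 \sup_{v\in\Z^d}\Bigl|C_\alpha(v,t)-\frac{\chi_\alpha}{(4\pi D_\alpha t)^{d/2}}
 \,\e^{-|v|^2/4D_\alpha t}\Bigr|\leq C\,t^{-d/2-1}.
\end{equation}
\item The variance grows linearly: for some constant $b_\alpha$,
\begin{equation}\label{eq:var}
 \Bigl|\sum_{v\in\Z^d}v_1^2\,C_\alpha(v,t)-2\chi_\alpha D_\alpha t-b_\alpha\Bigr|
 \leq C\e^{-\gamma t}.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
The completion of the local observables for $\iip{\cdot,\cdot}_0$ is the usual
Hilbert space of extensive observables \cite{Sp,Do}. By density, part (1) shows
that its invariant vectors are exactly the linear combinations of
$q^0,\dots,q^3$. Thus quasi-local conservation laws are excluded along with the
local ones.
\end{remark}

\begin{remark}
The degree $z_0$ is large and we have not tried to optimize it. The expansion
property of the tree is essential to the proof. On $\Z^d$, products of slow
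modes are expected to produce power law tails, so that \eqref{eq:proj} should
fail there. The corresponding problem on $\Z^d$ remains open.
\end{remark}

Several ingredients of the proof have precedents. The change of variables is a
spectral deformation in the sense of Aguilar and Combes \cite{AC}, driven by a
positive commutator as in Mourre theory \cite{Mo}. Jak\v si\'c and Pillet
\cite{JP} deformed the Liouvillian of a spin coupled to a free field in such a
way that a number operator appears as damping. In the physics literature,
exponential growth of operators has been tied to an approximate
$\mathfrak{sl}_2$ algebra formed by the size and the generator of the dynamics
\cite{LMZ,PC}; this motivates our choice of commutator. Many-body resonances
were proposed in \cite{Pr2}, and \cite{Zn} extracts diffusion constants
numerically from their dependence on the wave vector. Chains with a large
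chaotic cross section were studied in a mean field limit in \cite{GQS}. The main
new step is Lemma \ref{lem:mourre}, a commutator estimate on extensive
observables that fails only for energy and spin.

\subsection{The Green--Kubo Formula}

\begin{corollary}\label{cor}
Under the conditions of the theorem,
$|\re\iip{j^\alpha,j^\alpha}_t|\leq C\e^{-\gamma t}$ for $t\geq0$. In
particular the Drude weights vanish. Moreover,
\begin{equation}
 0<D_\alpha=\frac1{\chi_\alpha}\int_0^\infty\re\iip{j^\alpha,j^\alpha}_t\,
 \mathrm dt<\infty .
\end{equation}
\end{corollary}

\subsection{Example}

\subsubsection*{One Polarized Spin}
Let $\beta=\lambda=0$. Prepare the spin at $o$ in the up state and leave all
others maximally mixed. This state has density $1+\sigma^3_o$ with respect to
the normalized trace. At time $t$ the total magnetization in the cross section
$\{u=v\}$ is exactly $C_3(v,t)$, and $\chi_3=1$. So \eqref{eq:llt} describes the
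actual spreading of this magnetization under the Schr\"odinger equation, with no
linear response approximation.

\section{Proofs}

\subsection{Proof of the Theorem}
Constants $C,c>0$ may change from line to line. They can depend on $d,z,V$ and
on the observables at hand, but not on $\beta,\lambda,t$ or the wave vector $k$.
Constants $C_d$ depend on $d$ only.

\subsubsection*{Potentials and Wave Vectors}
Let $\cK$ be the completion of the local observables in the normalized
Hilbert--Schmidt product. The Pauli strings $P$ form an orthonormal basis. At
each site we write $\ket0$ for the identity and $\ket a$ for $\sigma^a$, and
$\Omega$ is the identity string. A site is \emph{excited} if it is not in the
state $\ket0$. Let $n_x$ be the corresponding projection, $N=\sum_xn_x$ and
$Q_X=\prod_{x\in X}(1-n_x)$.

A \emph{potential} $\Phi$ is a family of operators $\Phi(X)$ on $\cK$, indexed
by finite connected sets and acting on the tensor factors in $X$. We set
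$\Phi_\La=\sum_{X\subset\La}\Phi(X)$ and
\[
 \norm\Phi_\kappa:=\sup_x\sum_{X\ni x}\e^{\kappa|X|}\norm{\Phi(X)},\qquad
 [\Phi,\Psi](Z):=\sum_{X\cup Y=Z,\ X\cap Y\neq\emptyset}[\Phi(X),\Psi(Y)].
\]
We call $\Phi$ \emph{admissible} if it is translation covariant and
$\Phi(X)Q_X=Q_X\Phi(X)=0$ for all $X$. Commutators of admissible potentials are
admissible. We identify an admissible $\Phi$ with the matrix of $\sum_X\Phi(X)$
in the Pauli basis.

Translations act freely on the strings $P\neq\Omega$. Let $\cH$ be the $\ell^2$
space over the orbits $[P]$. On it $N\geq1$ is well defined, and we put
$\cD_\nu=\operatorname{Dom}(\e^{\nu N})$. Let $\xi(P)\in\mathbb R^d$ be the
centre of the smallest box containing $u(x)$ for all excited sites $x$ of $P$.
Given $k\in\mathbb C^d$, we identify $\psi\in\cH$ with the function
\begin{equation}\label{eq:bloch}
 \Psi(P)=\e^{\ii k\cdot\xi(P)}\psi([P]).
\end{equation}
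An admissible $\Phi$ maps functions of this form to functions of this form, and
so defines an operator $\Phi_k$ on $\cH$. The map $\Phi\mapsto\Phi_k$ respects
commutators and, for real $k$, adjoints. For summable $\phi\perp\Omega$ in $\cK$
put $\phi_k([P])=\sum_{g\in\Gamma}\e^{-\ii k\cdot\xi(gP)}\phi(gP)$. Then
$(\Phi\phi)_k=\Phi_k\phi_k$ and, for real $k$,
\begin{equation}\label{eq:parseval}
 \ip{\phi'_k,\phi_k}=\sum_{g\in\Gamma}\e^{-\ii k\cdot u(g)}\ip{g\phi',\phi}.
\end{equation}

Part (a) of the next lemma is standard, cf.\ \cite{ADHH}. Part (b) is the
counting argument of \cite{CDS}. Being an $\ell^1$ estimate, it survives the
passage to orbits.

\begin{lemma}\label{lem:count}
\textup{(a)} For $\kappa\geq0$,
$\norm{\ad_{\Phi_n}\cdots\ad_{\Phi_1}\Psi}_\kappa\leq
4^nn!\,\norm\Psi_{\kappa+1}\prod_j\norm{\Phi_j}_{\kappa+2}$.

\textup{(b)} If $\Phi$ is admissible, $|\im k|_1\leq1$ and $0\leq\nu\leq1$, then
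\begin{equation}\label{eq:count}
 |\ip{\phi,\Phi_k\psi}|\leq\norm\Phi_4\norm{N^{1/2}\phi}\norm{N^{1/2}\psi},
 \qquad
 \norm{\e^{\nu N}\Phi_k\psi}\leq\norm\Phi_4\norm{N\e^{\nu N}\psi}.
\end{equation}
The same bounds hold for $\Phi$ on $\cK$.
\end{lemma}

\begin{proof}
(a) A term $[\Phi(X),\Psi(Y)]$ that contributes at $x$ has $x\in X$ or $x\in Y$.
In the first case the sum over all $Y$ meeting $X$ costs $|X|\norm\Psi_\kappa$,
and the second case is symmetric. As $|X|\leq\e^{\delta|X|}/(\e\delta)$, we get
$\norm{[\Phi,\Psi]}_\kappa\leq\frac4{\e\delta}\norm\Phi_{\kappa+1}
\norm\Psi_{\kappa+\delta}$ for $0<\delta\leq1$. Iterate with $\delta=1/n$ and
use $n^n\leq\e^nn!$.

(b) If $\ip{P',\Phi(X)P}\neq0$, then $P$ and $P'$ agree outside $X$ and both
have an excited site in $X$. Hence $N$ and each component of $\xi$ change by at
most $|X|$, and $N(P')\leq(1+|X|)N(P)$. Each row and column of $\Phi(X)$ has
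$\ell^1$ norm at most $2^{|X|}\norm{\Phi(X)}$. It follows that the row and the
column of $\Phi_k$ at $[P]$ have $\ell^1$ norm at most $N(P)\norm\Phi_4$. The
same is true for $N^{1/2}\e^{\nu N}\Phi_k\e^{-\nu N}N^{-1/2}$. The Schur test
gives both bounds.
\end{proof}

Iterating \eqref{eq:count}, we find for admissible potentials and
$0\leq\nu'<\nu\leq1$
\begin{equation}\label{eq:ovs}
 \norm{\e^{\nu'N}\Phi_{1,k}\cdots\Phi_{n,k}\psi}\leq
 \frac{n!}{(\nu-\nu')^n}\,\norm{\e^{\nu N}\psi}\prod_j\norm{\Phi_j}_4 .
\end{equation}
So $\cD_\nu$, $\nu>0$, consists of analytic vectors. By Nelson's theorem
\cite[Theorem X.39]{RS} and \eqref{eq:count}, a skew-symmetric admissible
potential with $\norm\Phi_4<\infty$ is essentially skew-adjoint on the finitely
supported vectors, both on $\cK$ and, for real $k$, on $\cH$.

\subsubsection*{The Positive Commutator}
On one site let $\eta^a=\ket0\bra a$ and $T^a=\frac12[\sigma^a,\cdot\,]$. The
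$T^a$ annihilate $\ket0$ and are the spin-$1$ matrices on the excited states,
with $T^aT^b=\delta_{ab}n-\ket b\bra a$. Since
$\frac12\{\sigma^a,\cdot\,\}=\eta^a+\eta^{a*}$, an edge $e=\{x,y\}$ satisfies
\[
 \tfrac12[\sigma_x\cdot\sigma_y,\cdot\,]=r_e+r_e^*,\qquad
 r_e:=\sum_a\bigl(T^a_x\eta_y^{a*}+\eta_x^{a*}T_y^a\bigr),\qquad\norm{r_e}=2.
\]
The operator $r_e$ requires exactly one end of $e$ to be excited, and it excites
the other. Let $R=\ii\sum_er_e$, a real matrix that raises $N$ by one. The
Heisenberg dynamics at $\lambda=0$ is generated by $\cL^\circ=R-R^*$. We define
\begin{equation}\label{eq:G}
 S:=R+R^*,\qquad G:=[R^*,R],\qquad\text{so that}\qquad[S,\cL^\circ]=2G.
\end{equation}
These potentials are admissible, and $G$ commutes with $N$.

We first bound $G$ on a star with centre $x$ and $m$ leaves. Let $r$ be the sum
of $r_e$ over its edges. Let $\nu$ count the excited leaves and put $J=n_x+\nu$.
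Let $p$ project, on the sites of the star, onto the unit vector
$(3m)^{-1/2}\sum_{y,a}\sigma_x^a\sigma_y^a$, where $y$ runs over the leaves.

\begin{lemma}\label{lem:star}
We have $\norm{r\psi}\leq2\sqrt m\norm{J^{1/2}\psi}$,
$\norm{r^*\psi}\leq\sqrt{2m}\norm{J^{1/2}\psi}$, and
\begin{equation}\label{eq:star}
 [r^*,r]\geq m\bigl(2n_x-\tfrac53\nu-\tfrac13p\bigr)-9J.
\end{equation}
\end{lemma}

\begin{proof}
Let $\sB^a=\sum_y\eta^a_y$ and $\sF^a=\sum_yT^a_y$. Operators without a site
index act on the centre, and repeated spin indices are summed. Then
$r=T^a\sB^{a*}+\eta^{a*}\sF^a$. As $r$ raises $J$ by one and vanishes at $J=0$,
we may fix $J=l+1\geq1$. Write $\psi=\ket0\psi_0+\ket a\psi_a$, where $\psi_0$
has $l+1$ excited leaves and $\psi_a$ has $l$. Put $w_0=\norm{\psi_0}$ and
$w^2=\sum_a\norm{\psi_a}^2$. We have
\[
 r\psi=Y+\ket a\sF^a\psi_0,\qquad Y:=T^a\sB^{a*}\psi,\qquad
 r^*\psi=T^a\sB^a\psi+\ket0\sF^a\psi_a .
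\]
The total spin of $l$ excited leaves is at most $l$, so
\begin{equation}\label{eq:F}
 \norm{\ket a\sF^a\psi_0}^2\leq(l+1)(l+2)w_0^2,\qquad
 \norm{\sF^a\psi_a}^2\leq l(l+1)w^2 .
\end{equation}

Define $X_{ab}=\sB^a\psi_b$, viewed as a vector with two spin-$1$ indices. It is
the sum over the leaves of $X^y_{ab}=\eta_y^a\psi_b$. To each configuration of
$l-1$ excited leaves at most $m-l+1$ of the $X^y$ contribute. Thus, for every
matrix $M\geq0$ on $\mathbb C^3\otimes\mathbb C^3$,
\begin{equation}\label{eq:CS}
 \ip{X,MX}\leq(m-l+1)\sum_y\ip{X^y,MX^y}.
\end{equation}
Let $\pi_0$ be the singlet projection on $\mathbb C^3\otimes\mathbb C^3$ and
$\Sigma=T^a\otimes T^a=\mathrm{Flip}-3\pi_0$. The eigenvalues of $\Sigma$ are
$1,-1$ and, on the singlet, $-2$. Normal ordering the $\sB$'s gives
\[
 \norm Y^2=I+\norm X^2-3\norm{\pi_0X}^2,\qquad
 \norm Y^2-\norm{T^a\sB^a\psi}^2=I+\ip{X,\Sigma X},
\]
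where $I=\ip{\psi,T^aT^b[\sB^a,\sB^{b*}]\psi}$. From
$[\eta^a,\eta^{b*}]=\delta_{ab}(1-n)-\ket b\bra a$ we obtain
\[
 I=(2m-3l)w^2+3\sum_y\norm{\pi_0X^y}^2,\qquad\text{so}\qquad
 (2m-3l)w^2\leq I\leq2mw^2 .
\]
By \eqref{eq:CS}, $\norm X^2\leq mlw^2$, and hence $\norm Y^2\leq m(l+2)w^2$.
Since $w_0=0$ unless $l+1\leq m$, this and \eqref{eq:F} give
$\norm{r\psi}^2\leq2m(J+1)\norm\psi^2$. Both norm bounds follow. They also give
\[
 2\norm Y\,\norm{\ket a\sF^a\psi_0}\leq\tfrac32m(l+1)w_0^2+\tfrac23(l+2)^2w^2 .
\]
Collecting terms,
\begin{equation}\label{eq:star1}
 \norm{r\psi}^2-\norm{r^*\psi}^2\geq-\tfrac32m(l+1)w_0^2
 +\bigl(2m-\tfrac53l^2-\tfrac{20}3l-\tfrac83\bigr)w^2+\ip{X,\Sigma X}.
\end{equation}

If $l=0$, then $X=0$. If $l=1$, we use $\Sigma\geq-1-\pi_0$ and
$\norm{\pi_0X}^2=m\norm{p\psi}^2$ to get
\[
 \ip{X,\Sigma X}\geq-m\bigl(w^2+\norm{p\psi}^2\bigr)
 \geq-m\bigl(\tfrac53w^2+\tfrac13\norm{p\psi}^2\bigr).
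\]
If $l\geq2$, we use $-\Sigma\leq M:=\frac23(1-\Sigma)$, where $M\geq0$. The rule
for adding angular momenta gives
$\sum_y\ip{X^y,\Sigma X^y}=\ip{\psi,T^a\sF^a\psi}\geq-(l+1)w^2$. Then
\eqref{eq:CS} yields
\[
 -\ip{X,\Sigma X}\leq(m-l+1)\tfrac23(2l+1)w^2\leq\tfrac53l(m-l+1)w^2 .
\]
Here the terms in $l^2$ cancel against those of \eqref{eq:star1}. In each of the
three cases we arrive at \eqref{eq:star}.
\end{proof}

Let $\Pi$ be the orthogonal projection in $\cH$ onto the span of the four
vectors obtained at $k=0$ from $\sigma_o^a$ and from the energy density at
$\lambda=0$. It commutes with $N$. These vectors are annihilated by
$\cL^\circ_0$, by \eqref{eq:cont}, and they are eigenvectors of $N$. Hence
$R_0\Pi=R_0^*\Pi=0$.

\begin{lemma}\label{lem:mourre}
If $z\geq z_0(d)$, there is $c>0$ such that for all $k\in[-\pi,\pi]^d$
\begin{equation}\label{eq:mourre}
 G_k\geq c\bigl(|k|^2+N\Pi^\perp\bigr).
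\end{equation}
\end{lemma}

\begin{proof}
We fix the value of $N$. All operators below are then bounded.

\emph{Step 1: a bound on $\cK$.} Root the transversal tree through $o$ at $o$,
and every other transversal tree at an arbitrary site. Each site $x$ is the
centre of the star formed with its $m\in\{z-1,z\}$ children. Denote the objects
of Lemma \ref{lem:star} for this star by $r_x,\nu_x,J_x,p_x$. Let $\phi\in\cK$
be a unit vector with $N$ excited sites and $n_o\phi=\phi$, and let
$\ip{\,\cdot\,}$ be the expectation in $\phi$.

The terms of $G=\sum_{e,f}[r_e^*,r_f]$ with $e\cap f\neq\emptyset$ fall into
three groups. The first is $\sum_x[r_x^*,r_x]$. The second consists of the terms
$[r_e^*,r_x]$ and their adjoints, where $e$ is one of the at most $2d+1$ edges
at $x$ outside its star. Write
$\ip{[r_e^*,r_x]}=\ip{r_e\phi,r_x\phi}-\ip{r_x^*\phi,r_e^*\phi}$. The vector
$r_x\phi$ has $J_x\geq2$, while $r_e$ raises $J_x$ by at most one, and $r_e^*$
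requires $x$ to be excited. So only the part of $\phi$ with $J_x\geq1$
contributes, and Lemma \ref{lem:star} gives
$|\ip{[r_e^*,r_x]}|\leq7\sqrt z\ip{J_x}$. Note that $\sum_xJ_x\leq2N$.

In each remaining term one of $e,f$ is longitudinal, and each longitudinal edge
occurs in at most $C_d$ of them. Such a term has norm at most $8$. By the
argument just given, it vanishes unless that edge has an excited site on both
sides of the matrix element. So the third group contributes at most $C_dN$.

The root $o$ is excited and is nobody's child, whence $\sum_x\nu_x\leq N-1$ on
$\phi$. Summing \eqref{eq:star}, we obtain
\begin{equation}\label{eq:rooted}
 \ip G\geq z\Bigl(2N-\tfrac53(N-1)-\tfrac13\sum_x\ip{p_x}\Bigr)-C_d\sqrt z\,N .
\end{equation}
Let $\theta_x$ indicate that $x$ is excited, has exactly one excited child, and
that this child has no excited child. The pairs counted in this way are
disjoint, so $\sum_x\theta_x\leq\lfloor N/2\rfloor$. Let $m_x$ count the
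children of $x$ that have an excited child; then $\sum_xm_x\leq N$. Fix the
configuration outside the star of $x$. Only $m_x$ of the $m$ possible positions
of the excited child contribute to $p_x(1-\theta_x)\phi$. Therefore
$\norm{p_x\phi}\leq\ip{\theta_x}^{1/2}+(\ip{m_x}/m)^{1/2}$, and by
Cauchy--Schwarz
\begin{equation}\label{eq:p}
 \sum_x\ip{p_x}\leq\lfloor N/2\rfloor+3N/\sqrt{z-1}.
\end{equation}

\emph{Step 2: passage to orbits.} Let $\psi\in\cH$ be a unit vector with $N$
excited sites and let $\Psi$ be given by \eqref{eq:bloch}. Each orbit has
exactly $N$ members in which $o$ is excited. So $\phi=N^{-1/2}n_o\Psi$ is a unit
vector in $\cK$. Likewise, in $\ip{n_o\Psi,Gn_o\Psi}$ each orbit of pairs
$(P',P)$ is counted once for every site that is excited in both strings. If
$\ip{P',GP}\neq0$, the number of such sites is $N$ or $N-1$. Thus
\begin{equation}\label{eq:anchor}
 N\ip{\phi,G\phi}=(N-1)\ip{\psi,G_k\psi}+\ip{\psi,G'_k\psi},
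\end{equation}
where $G'$ is the part of $G$ that preserves the set of excited sites. It is
bounded above by the corresponding part of $R^*R$. If $l_x$ counts the excited
neighbours of $x$, this gives
\[
 G'\leq\sum_x(1-n_x)\sum_a\Bigl(\sum_{y\sim x}T_y^a\Bigr)^2
 \leq\sum_x l_x(l_x+1)\leq2(z+2d)N+2N^2 .
\]
In the last step we used that two sites have at most two common neighbours. The
bound holds for each set of excited sites separately, hence also for $G_k'$.
Together with \eqref{eq:rooted} and \eqref{eq:anchor},
\begin{equation}\label{eq:key}
 (N-1)\ip{\psi,G_k\psi}\geq\frac{zN}3\Bigl(N-1-\sum_x\ip{p_x}\Bigr)
 -C_d\sqrt z\,N^2 .
\end{equation}
For $N\geq3$ we have $N-1-\lfloor N/2\rfloor\geq N/4$. By \eqref{eq:p}, the
right side of \eqref{eq:key} is then at least $N^2(z/12-C_d\sqrt z)$. So
$G_k\geq N$ on these sectors once $z\geq z_0(d)$.

\emph{Step 3: $N=2$.} Now $p_x\phi=0$ for $x\neq o$. Also $p_o\phi=0$ if
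\[
 \ell(\psi):=\sum_{y\text{ child of }o}\ \sum_a\Psi(\sigma_o^a\sigma_y^a)=0 .
\]
By \eqref{eq:key}, $\ip{\psi,G_k\psi}\geq\norm\psi^2$ on $\ker\ell$ for large
$z$. The operator $G_k$ commutes with spin rotations, and the orthogonal
complement of the singlets lies in $\ker\ell$. It remains to treat singlets,
$\Psi=\sum_{\{x,y\}}K_{xy}\,\sigma_x\cdot\sigma_y$. There is no singlet with
$N=1$, so $R_k^*\psi=0$ and $\ip{\psi,G_k\psi}=\norm{R_k\psi}^2$. Splitting off
the component orthogonal to $\ker\ell$, we find, uniformly in $k$,
\begin{equation}\label{eq:fred}
 \norm\psi\leq C\bigl(\norm{R_k\psi}+|\ell(\psi)|\bigr).
\end{equation}

For distinct sites $x\sim y\sim y'$, the coefficient of
$\sigma_x\cdot(\sigma_y\times\sigma_{y'})$ in $R\Psi$ is $K_{yy'}-K_{xy}$. Here
we used $x\not\sim y'$. So the values of $K$ on adjacent edges differ by at most
$\norm{R_k\psi}$. A transversal edge $e$ at $o$ and its translate $s_ie$ are
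both adjacent to $\{o,s_i\}$, and $K_{s_ie}=\e^{\ii k_i}K_e$. Hence
$|1-\e^{\ii k_i}||K_e|\leq2\norm{R_k\psi}$. It follows that
$|k||\ell(\psi)|\leq C\norm{R_k\psi}$, and then by \eqref{eq:fred} that
$|k|\norm\psi\leq C\norm{R_k\psi}$.

At $k=0$, \eqref{eq:fred} shows that $R_0$ has closed range on these singlets
and a kernel of dimension at most one. That kernel contains the energy. Thus
\[
 \norm{\Pi^\perp\psi}\leq C\norm{R_0\psi}
 \leq C\norm{R_k\psi}+C|k|\norm\psi\leq C\norm{R_k\psi}.
\]
This proves \eqref{eq:mourre} for $N=2$.

\emph{Step 4: $N=1$.} Here $\Pi^\perp=0$, $R_k^*=0$, and
$G_k=R_k^*R_k=4\sum_i(1-\cos k_i)$.
\end{proof}

\subsubsection*{The Gibbs State}
We now rotate the Gibbs state into the vector $\Omega$. The temperature then
becomes a small admissible perturbation of $\cL^\circ$.

\begin{lemma}\label{lem:gibbs}
Let $|\beta|+|\lambda|$ be small. Then $\omega$ exists, and there is a real,
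skew-symmetric, admissible potential $\cL$ with all symmetries of $H$ and
\[
 \norm{\cL-\cL^\circ}_5\leq C(|\beta|+|\lambda|).
\]
There is a linear map $A\mapsto\hat A\in\Omega^\perp$ on local observables that
is covariant under these symmetries and sends $\ii[H,A]$ to $\cL\hat A$. The
vector $\hat A_k$ is a bounded analytic $\cD_1$-valued function for
$|\im k|_1<1$, and it differs from its value at $\beta=0$ by $O(\beta)$. The sum
$\sum_x\e^{|x|}|\omega(B_x^*;\tau_t(A))|$ is locally bounded in $t$, and for
real $k$
\begin{equation}\label{eq:rep}
 \sum_x\e^{-\ii k\cdot u(x)}\omega\bigl(B_x^*;\tau_t(A)\bigr)
 =\ip{\hat B_k,\e^{t\cL_k}\hat A_k}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\mu=3+\log(z+2d)$ and $\kappa=\mu+5$. Consider the flow of potentials
\[
 \partial_s\Phi=[\Phi,\Theta],\qquad
 \Theta(X):=-\tfrac12[\Phi(X),Q_X],\qquad
 \Phi(X)|_{s=0}=\tfrac12\{H(X),\cdot\,\}.
\]
It keeps $\Phi(X)$ real symmetric. Thus $\Theta(X)$ is real skew-symmetric, with
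$\norm{\Theta(X)}\leq\frac12\norm{\Phi(X)}$. The equation for $\Phi(Z)$ involves
only subsets of $Z$. So we may solve it in finite volumes $\La$, and the
solutions are consistent and covariant.

Let $M$ bound $\norm\Phi_{\kappa+3}$ at $s=0$ for all $|\lambda|\leq1$. Put
$\kappa_s=\kappa+3-3M|s|$,
$f_x=\sum_{x\in X\subset\La}\e^{\kappa_s|X|}\norm{\Phi(X)}$ and $f=\max_xf_x$.
As in Lemma \ref{lem:count}(a), the upper derivative of $f_x$ with respect to
$|s|$ is at most
\[
 (2f-3M)\sum_{x\in X\subset\La}|X|\e^{\kappa_s|X|}\norm{\Phi(X)}.
\]
Hence $f$ never exceeds $M$. The flow therefore exists for $|s|\leq1/(3M)$, with
$\norm\Phi_{\kappa+2}\leq M$.

Let $U$ solve $\partial_sU=U\Theta_\La$ with $U=1$ at $s=0$. It is unitary, and
$\Phi_\La=U^*\frac12\{H_\La,\cdot\,\}U$. Since
$\Theta_\La\Omega=-\frac12(\Phi_\La-\ip{\Omega,\Phi_\La\Omega})\Omega$, the
vector $U\Omega$ at $s=\beta$ is the normalized positive multiple of
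$\e^{-\beta H_\La/2}$. From now on $s=\beta$.

For a potential $\Psi$, solve $\partial_s\tilde\Psi=[\tilde\Psi,\Theta]$ with
initial value $\Psi$ by its Dyson series. By Lemma \ref{lem:count}(a),
\begin{equation}\label{eq:dress}
 \norm{\tilde\Psi-\Psi}_\kappa\leq C|\beta|\norm\Psi_{\kappa+1},\qquad
 \tilde\Psi_\La=U^*\Psi_\La U .
\end{equation}
Let $\cL$ be the result for $\Psi(X)=\ii[H(X),\cdot\,]$. As $U\Omega$ commutes
with $H_\La$, we have $\cL_\La\Omega=0$ for every $\La$. Induction on $|Z|$,
with $\La=Z$, gives $\cL(Z)\Omega=0$. By skew-symmetry $\cL$ is admissible.

Next let $\Psi$ have the single term ``left multiplication by $A$'', placed on a
connected set that contains $o$ and the support of $A$. All terms of
$\tilde\Psi$ then contain $o$, so
$\sum_Z\e^{\kappa|Z|}\norm{\tilde\Psi(Z)}<\infty$. In particular
$\omega_\La(A)=\ip{\Omega,\tilde\Psi_\La\Omega}$ converges. Let $\hat A^\La$ be
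the component of $\tilde\Psi_\La\Omega$ orthogonal to $\Omega$, and let
$\hat A=\lim_\La\hat A^\La$. The term $\tilde\Psi(Z)\Omega$ has $\ell^1$ norm at
most $2^{|Z|}\norm{\tilde\Psi(Z)}$ and is supported on strings with
$N,|\xi|_\infty\leq|Z|$. This gives the stated properties of $\hat A_k$. In
finite volume,
\[
 \omega_\La\bigl(B^*;\e^{\ii tH_\La}A\e^{-\ii tH_\La}\bigr)
 =\ip{\hat B^\La,\e^{t\cL_\La}\hat A^\La},
\]
and $\cL_\La\hat A^\La$ is the vector associated with $\ii[H_\La,A]$. The
operators $\cL_\La$ converge to $\cL$ on the finitely supported vectors, which
form a core. So the unitary groups converge strongly. In the limit we find that
$\ii[H,A]$ is sent to $\cL\hat A$, and that
$\omega(B_x^*;\tau_t(A))=\ip{x\hat B,\phi_t}$ with $\phi_t:=\e^{t\cL}\hat A$.

It remains to sum over $x$. Let $W_X=\sum_{x\in X}\e^{\mu|x|}n_x$ and
$W=W_\Gamma$. For connected $X$, admissibility gives
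\[
 \pm[W,\cL(X)]\leq2\norm{\cL(X)}\norm{W_X}(1-Q_X)
 \leq2|X|\e^{\mu|X|}\norm{\cL(X)}\,W_X .
\]
Hence $\pm[W,\cL_\La]\leq CW$. Gr\"onwall's inequality and Fatou's lemma give
$\ip{\phi_t,W\phi_t}\leq C\e^{C|t|}$. If $y$ is excited in $P$, then
$W(gP)\geq\e^{\mu|gy|}$. Since $\sum_x\e^{(2-\mu)|x|}<\infty$, we obtain
\[
 \Bigl(\sum_g\e^{|gy|}|\phi_t(gP)|\Bigr)^2\leq C\sum_gW(gP)|\phi_t(gP)|^2 .
\]
This proves the claimed summability. It also shows that $(\phi_t)_k$ is locally
bounded in $\cH$, that \eqref{eq:parseval} applies, and that the equation
$\partial_t\phi_t=\cL\phi_t$ may be summed over each orbit. Thus $(\phi_t)_k$
solves $\partial_t\psi=\cL_k\psi$ when tested against finitely supported
vectors. These form a core of $\cL_k$, so $(\phi_t)_k=\e^{t\cL_k}\hat A_k$.
\end{proof}

\subsubsection*{The Deformed Generator}
For small $\theta>0$, Lemma \ref{lem:count}(a) allows us to define the real
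admissible potential
\[
 \cM:=\sum_{n\geq0}\frac{(-\theta)^n}{n!}\ad_S^n\cL,
\]
which is formally $\e^{-\theta S}\cL\e^{\theta S}$. Define $\cM^\circ$ in the
same way from $\cL^\circ$. Then
\begin{equation}\label{eq:Mdiff}
 \norm{\cM-\cM^\circ}_4\leq C(|\beta|+|\lambda|).
\end{equation}
We regard $\cM_k$ as a form on $\operatorname{Dom}(N^{1/2})$. By \eqref{eq:ovs},
the power series $\e^{\pm\theta S_k}$ map $\cD_{3/4}$ boundedly into $\cD_{1/2}$
for small $\theta$.

\begin{lemma}\label{lem:deform}
There are $\theta,\gamma_0>0$ such that
$\cM_0^\circ\Pi=\Pi\cM_0^\circ=0$ and, for $k\in[-\pi,\pi]^d$,
\begin{equation}\label{eq:damp}
 \re\cM^\circ_k\leq-2\gamma_0\bigl(|k|^2+N\Pi^\perp\bigr).
\end{equation}
If $|\beta|+|\lambda|$ is small, then for these $k$ the form $\cM_k$ generates a
holomorphic semigroup, and for $t\geq0$
\begin{equation}\label{eq:similar}
 \ip{\hat B_k,\e^{t\cL_k}\hat A_k}=
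 \ip{\e^{\theta S_k}\hat B_k,\ \e^{t\cM_k}\e^{-\theta S_k}\hat A_k}.
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from $R_0\Pi=R_0^*\Pi=0$. By \eqref{eq:G},
$\cM^\circ=\cL^\circ-2\theta G+\cR$ with $\norm\cR_4\leq C\theta^2$, and
$\cR_0\Pi=\Pi\cR_0=0$. By \eqref{eq:count}, $N^{-1/2}\cR_kN^{-1/2}$ is analytic
and bounded by $C\theta^2$ for $|\im k|_1<1$. The inversion of all $s_i$ fixes
the range of $\Pi$ pointwise and turns $\cR_k$ into $\cR_{-k}$. So
$\Pi\cR_k\Pi$ is even in $k$. Cauchy's estimates now give, for real $k$,
\[
 |\ip{\psi,\cR_k\psi}|\leq
 C\theta^2\bigl(|k|\norm\psi+\norm{N^{1/2}\Pi^\perp\psi}\bigr)^2 .
\]
Since $\re\cL^\circ_k=0$, Lemma \ref{lem:mourre} yields \eqref{eq:damp} for
small $\theta$. We fix such a $\theta$.

By \eqref{eq:count}, \eqref{eq:Mdiff} and \eqref{eq:damp}, the form $\cM_k$ is
bounded by $CN$ and satisfies $\re\cM_k\leq-cN+C$. So $-\cM_k$ is closed and
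sectorial, and $\cM_k$ generates a holomorphic semigroup
\cite[Chapters VI and IX]{Ka}. For $\psi\in\cD_\nu$ with $\nu>3/4$ we have
$\cM_k\e^{-\theta S_k}\psi=\e^{-\theta S_k}\cL_k\psi$, because both sides are
absolutely convergent power series in $\theta$ with the same coefficients. In
the same way,
$\ip{\e^{\theta S_k}\phi,\e^{-\theta S_k}\psi}=\ip{\phi,\psi}$ for
$\phi,\psi\in\cD_{3/4}$. Hence the two sides of \eqref{eq:similar} have the same
Taylor coefficients at $t=0$. By \eqref{eq:ovs}, both equal their Taylor series
for small $t\geq0$. Both are real analytic for $t>0$: the left side because
$\hat A_k$ is an analytic vector of a unitary group, the right side because the
semigroup is holomorphic. So they agree for all $t\geq0$.
\end{proof}

We now have the situation of \cite{CDS}, a damping proportional to the number of
excited sites, apart from the four modes in the range of $\Pi$. These are
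followed by ordinary perturbation theory. Let $b=\norm{\cM^\circ}_4$ and
\[
 \Delta=\Bigl\{\zeta\in\mathbb C:\ \re\zeta\geq-\gamma_0
 -\frac{\gamma_0}{2b}|\im\zeta|\Bigr\}.
\]
Let $\psi$ be a unit vector in the range of $\Pi^\perp$, let $\zeta\in\Delta$,
and put $w=\ip{\psi,(\zeta-\cM_0^\circ)\psi}$. Then \eqref{eq:count} and
\eqref{eq:damp} give
$\re w+\frac{\gamma_0}{2b}|\im w|\geq\frac{\gamma_0}2\ip{\psi,N\psi}$. By the
Lax--Milgram lemma, $N^{1/2}(\zeta-\cM_0^\circ)^{-1}N^{1/2}$ is uniformly
bounded for $\zeta\in\Delta$ with $|\zeta|\geq\gamma_0/2$. On the other hand,
for small complex $k$,
\[
 \norm{N^{-1/2}(\cM_k-\cM_0^\circ)N^{-1/2}}\leq C(|k|+|\beta|+|\lambda|).
\]
A Neumann series extends the resolvent bound to $\cM_k$, for $k$ in a fixed
complex neighbourhood of $0$ and small $|\beta|+|\lambda|$. We integrate the
resolvent over $\partial\Delta$ and over the circle $|\zeta|=\gamma_0/2$. This
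gives
\begin{equation}\label{eq:split}
 \e^{t\cM_k}=\e^{t\cM_k}\Pi(k)+O(\e^{-\gamma_0t}),\qquad t\geq1,
\end{equation}
where the Riesz projection $\Pi(k)$ is analytic in $k$ and close to $\Pi$. It
commutes with spin rotations, so its range is the sum of one singlet and one
triplet. By Schur's lemma, $\cM_k$ acts on these as analytic scalars $E_0(k)$
and $E_1(k)=E_2(k)=E_3(k)$, of modulus less than $\gamma_0/2$.

Let $\hat C_\alpha(k,t)$ be the left side of \eqref{eq:rep} for $A=B=q^\alpha$.
By \eqref{eq:similar} and \eqref{eq:split}, for small real $k$ and $t\geq1$,
\begin{equation}\label{eq:pole}
 \hat C_\alpha(k,t)=Z_\alpha(k)\,\e^{tE_\alpha(k)}+O(\e^{-\gamma_0t}).
\end{equation}
Both $Z_\alpha$ and the remainder extend analytically, with uniform bounds, to a
fixed complex neighbourhood of $k=0$. To see this, replace $k$ by $\bar k$ in
the first slot of \eqref{eq:similar}.

The continuity equation \eqref{eq:cont} and translation covariance give
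\begin{equation}\label{eq:contk}
 \cL_k\hat q^\alpha_k=\frac12\sum_y\bigl(\e^{\ii k\cdot u(y)}-1\bigr)
 \bigl(\widehat{j^\alpha_{oy}}\bigr)_k .
\end{equation}
In particular $\cL_0\hat q^\alpha_0=0$, and $\hat C_\alpha(0,t)=\chi_\alpha$ for
all $t$. The number $\chi_\alpha=\norm{\hat q_0^\alpha}^2$ is positive at
$\beta=\lambda=0$, hence also nearby. So \eqref{eq:pole} forces $E_\alpha(0)=0$
and $Z_\alpha(0)=\chi_\alpha$. The point symmetries show that $E_\alpha$ and
$Z_\alpha$ are invariant under permutations and sign changes of the $k_i$. Since
$\cM$ is real, $E_\alpha(-k)=\overline{E_\alpha(k)}$ for real $k$. Therefore
\begin{equation}\label{eq:disp}
 E_\alpha(k)=-D_\alpha|k|^2+O(|k|^4),\qquad
 Z_\alpha(k)=\chi_\alpha+O(|k|^2),
\end{equation}
with $D_\alpha$ real. At $\beta=\lambda=0$ the eigenvalue $E_\alpha(k)$ lies in
the numerical range of $\cM^\circ_k$, and \eqref{eq:damp} gives
$D_\alpha\geq2\gamma_0$. By \eqref{eq:Mdiff} and the Neumann series, $E_\alpha$
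changes by $O(|\beta|+|\lambda|)$, uniformly on the complex neighbourhood.
Cauchy's estimate then gives $D_\alpha\geq\gamma_0$ for small
$|\beta|+|\lambda|$. We can now read off the three statements.

\medskip\noindent
(1) Take $k=0$ in \eqref{eq:rep}, \eqref{eq:similar} and \eqref{eq:split}. As
$\cM_0\Pi(0)=0$, the quantity $\iip{B,A}_t$ converges at rate $\gamma_0$ to a
sesquilinear form $L(B,A)$ of rank at most four. Since $\cL_0\hat q_0^\alpha=0$,
\[
 L(q^\alpha,A)=\iip{q^\alpha,A}_0,\qquad L(B,q^\alpha)=\iip{B,q^\alpha}_0 .
\]
Rotation invariance gives
$L(q^\alpha,q^{\alpha'})=\chi_\alpha\delta_{\alpha\alpha'}$. The $5\times5$
determinant of $L$ on $(B,q^0,\dots,q^3)$ and $(A,q^0,\dots,q^3)$ vanishes. This
identifies $L(B,A)$ with the sum in \eqref{eq:proj}.

\medskip\noindent
(2) Choose $k_0>0$, independently of $\beta$ and $\lambda$, such that
\eqref{eq:pole} holds and $E_\alpha(k)\leq-D_\alpha|k|^2/2$ for real
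$|k|\leq k_0$. For these $k$, by \eqref{eq:disp},
\[
 \bigl|\hat C_\alpha(k,t)-\chi_\alpha\e^{-D_\alpha t|k|^2}\bigr|\leq
 C(|k|^2+t|k|^4)\,\e^{-D_\alpha t|k|^2/2}+C\e^{-\gamma_0t}.
\]
For the other $k\in[-\pi,\pi]^d$, \eqref{eq:damp} gives
$\re\cM^\circ_k\leq-cN$. After decreasing $\epsilon$ once more,
\eqref{eq:count} and \eqref{eq:Mdiff} give $\re\cM_k\leq-cN/2$. Then
$|\hat C_\alpha(k,t)|\leq C\e^{-ct/2}$ by \eqref{eq:similar}. We insert both
bounds in
\[
 C_\alpha(v,t)=\re\int_{[-\pi,\pi]^d}\frac{\mathrm dk}{(2\pi)^d}\,
 \e^{\ii k\cdot v}\,\hat C_\alpha(k,t)
\]
and extend the Gaussian integral to $\mathbb R^d$. This proves \eqref{eq:llt}.

\medskip\noindent
(3) By the summability in Lemma \ref{lem:gibbs}, the variance equals
$-\re\partial_{k_1}^2\hat C_\alpha(0,t)$. We differentiate \eqref{eq:pole},
using \eqref{eq:disp} for the main term and Cauchy's estimate for the remainder.
This gives \eqref{eq:var}, with $b_\alpha=-\re\partial_{k_1}^2Z_\alpha(0)$ and
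$\gamma=\gamma_0$. \qed

\subsection{Proof of the Corollary}
We drop the index $\alpha$ and take $k=(k_1,0,\dots,0)$ real. Since $\cL_k$ is
skew-adjoint, $\re\ip{\hat q_k,\cL_k\hat q_k}=0$, and Taylor's formula reads
\[
 \re\hat C(k,t)=\hat C(k,0)-\int_0^t(t-s)\,
 \re\ip{\cL_k\hat q_k,\e^{s\cL_k}\cL_k\hat q_k}\,\mathrm ds .
\]
By \eqref{eq:contk}, $\cL_k\hat q_k=\ii k_1\hat\jmath_k+O(k_1^2)$. By
\eqref{eq:rep}, $\ip{\hat\jmath_k,\e^{s\cL_k}\hat\jmath_k}$ is continuous in
$k$. Comparing the terms of order $k_1^2$, we find
\[
 \sum_vv_1^2\,C(v,t)=\sum_vv_1^2\,C(v,0)
 +2\int_0^t(t-s)\re\iip{j,j}_s\,\mathrm ds .
\]
By part (1) of the theorem, $\re\iip{j,j}_s$ converges to a limit at rate
$\gamma$. By part (3), the left side grows only linearly in $t$, so this limit
is zero. Dividing by $2t$ and letting $t\to\infty$ gives
$\chi D=\int_0^\infty\re\iip{j,j}_s\,\mathrm ds$. \qed

\end{document}
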